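# Switching under Hiding Projections, and Depth Hierarchy Theorems with the Exponent of Parity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Håstad proved that depth-$d$ circuits for Parity have size $2^{\Omega(n^{1/(d-1)})}$. No larger exponent of $n$ is known for any explicit function. The depth hierarchy theorems, in which the hard function itself has small circuits of depth $d+1$, give a much smaller exponent: about $1/(2d)$ in the worst case and about $1/(6d)$ on average.

We close this gap up to an arbitrarily small loss. For every fixed $d\ge3$ and $\varepsilon>0$, we give an explicit function with polynomial-size circuits of depth $d+1$ that no depth-$d$ circuit of size $2^{n^{(1-\varepsilon)/(d-1)}}$ computes on more than a $\frac12+\varepsilon$ fraction of the inputs. The same exponent separates $\Sigma_d$ from $\Pi_d$ circuits, with polynomially small advantage. In the worst case, the separation is superpolynomial up to depth $(1-\varepsilon)\log n/\log\log n$. We also show that the Sipser functions, which underlie the earlier hierarchy theorems, cannot attain this exponent when $d\geq4$.

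Our hard function repeatedly asks which word is absent from a list. The lower bounds follow from a switching lemma for random projections that hide which variables they leave free.

## 1 Introduction

### 1.1 Background

How much can one additional layer of gates save? We consider circuits of unbounded fan-in AND and OR gates. A circuit of depth at most $d$ is called $\Sigma_d$ if its output gate is OR, and $\Pi_d$ if it is AND.

Sipser [S83] showed that removing one layer can increase the size superpolynomially. Yao [Y85] and Håstad [H86] made the increase exponential: there is a linear-size formula of depth $d+1$ whose depth-$d$ circuits have size $2^{n^{\alpha}}$, where Håstad's proof gives $\alpha\approx 1/(2d)$. Rossman, Servedio and Tan [RST15] proved an average-case version. They constructed a linear-size depth-$d$ formula that cannot be approximated by depth-$d$ circuits of size $2^{n^{1/(6(d-1))}}$ with the opposite output gate.

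#### 1.1.1 The exponent of Parity

The natural benchmark for these results is Parity, whose depth-$d$ complexity is $2^{\Theta(n^{1/(d-1)})}$ [H86]. This bound was surpassed only recently [OAI26]. The strongest bound we know of for an explicit function is $2^{\Omega((n\log n)^{1/(d-1)})}$, due to Li and Zhong [LZ26], and its exponent is still $1/(d-1)$. This leaves the following question.

> *Can a function with polynomial-size circuits of depth $d+1$ be about as hard as Parity for depth $d$?*

The answer is positive for monotone circuits. Klawe, Paul, Pippenger and Yannakakis [KPPY84] gave a linear-size $\Pi_d$ formula whose monotone $\Sigma_d$ formulas have size $2^{\Omega(n^{1/(d-1)})}$. For general circuits, we are aware of positive answers only at the smallest depths. Håstad, Jukna and Pudlák [HJP95] handled $d=3$ in the worst case, and O'Donnell and Wimmer [OW07] handled $d=2$ on average.

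### 1.2 Our results

We answer the question at every constant depth, even on average. Throughout, $0<\varepsilon<\frac12$ and $n$ is sufficiently large.

**Theorem 1.1.** *Fix $d\ge3$ and $\varepsilon$. There is an explicit $F\colon\{0,1\}^n\to\{0,1\}$ such that:*

1. *$F$ has a $\Sigma_d$ circuit with $n^{1+O(1/(\varepsilon d))}$ wires.*
2. *Every $\Pi_d$ circuit of size at most $2^{n^{(1-\varepsilon)/(d-1)}}$ agrees with $F$ on at most a $\frac12+n^{-\Omega_{d,\varepsilon}(1)}$ fraction of the inputs.*

With one more layer we can defeat both kinds of output gate.

**Theorem 1.2.** *Fix $d\ge3$ and $\varepsilon$. There is an explicit $H\colon\{0,1\}^n\to\{0,1\}$ with polynomial-size circuits of depth $d+1$ such that every depth-$d$ circuit of size at most $2^{n^{(1-\varepsilon)/(d-1)}}$ agrees with $H$ on at most a $\frac12+\varepsilon$ fraction of the inputs.*

In the worst case, the depth may grow with $n$.

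**Theorem 1.3.** *For every $\varepsilon$ there is $\gamma>0$ such that the following holds whenever $3\le d\le\gamma\log n$. Some explicit function on $n$ bits has a circuit of depth $d+1$ with $n^{1+O(1/(\varepsilon d))}$ wires, and requires size at least $2^{n^{(1-\varepsilon)/(d-1)}}$ at depth $d$.*

The last bound is superpolynomial for all $d\le(1-2\varepsilon)\log n/\log\log n$. This is almost the entire range in which Parity requires superpolynomial size.

The exponent in these theorems is nearly optimal in the following sense: replacing $1-\varepsilon$ with $1+\varepsilon$ would improve the known lower bounds for arbitrary explicit functions. For fixed $d$, the worst-case bound becomes $2^{\Omega(n^{1/(d-1)}/\log n)}$ if the deeper circuit may have quasipolynomial size (Remark 6.2). Unlike [RST15], we prove the average-case results only for fixed depth.

The earlier hierarchy theorems use *Sipser formulas*. By this we mean read-once formulas with alternating levels of AND and OR gates, in which all gates on a level have the same fan-in. Our functions are not of this form, and the next result shows that this is unavoidable.

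**Theorem 1.4.** *Fix $d\ge3$. Every $\Pi_d$ Sipser formula on $n$ variables has a $\Sigma_d$ circuit of size $2^{n^{2/(3d-5)}\cdot\mathrm{polylog}(n)}$, and dually.*

For $d\ge4$ we have $2/(3d-5)<1/(d-1)$. Thus the monotone lower bound of [KPPY84] fails at these depths once negations are allowed.

#### 1.2.1 An example: one level of the construction

Let $V$ be the set of words of length $c$ over an alphabet of size $K$, and let $N=K^c$. Take a list of $N-1$ distinct words, and define its *output* to be the first letter of the missing word.

The statement "the output is $y$" says that there *exists* a word starting with $y$ that differs from *all* entries. We can use the outputs of $c$ lists as the letters of one entry in a higher list. The statement that this entry differs from a given word then begins with a universal quantifier, which merges with the universal quantifier above it. Hence each level of lists costs only one layer of gates.

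Now choose $K$ random words, one with each first letter. Starting from a random list that misses one of them, we can make any other one the missing word by changing a single entry. The list then depends on one variable $y\in[K]$, and its output is $y$. Someone who sees the list for one value of $y$ cannot tell which entries vary, since each does so with probability at most $K/N$.

We show that such a projection removes one layer from any circuit of size $2^{o(N/K^3)}$. It divides the number of variables by about $cN$. For large $c$, this is almost the rate at which random restrictions act on Parity.

### 1.3 Related work

Random projections were applied to hierarchy theorems in [RST15], and subsequently in [COST16, H16]. We follow the outline of [RST15]: the circuit simplifies, the hard function survives, and the projections preserve the uniform distribution. Our last step uses a coupling in the manner of [OW07].

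The hiding condition in Definition 3.1 is a large-alphabet version of a definition of Filmus, Meir and Tal [FMT23]. They proved that De Morgan formulas shrink under hiding projections. They also constructed such a projection for the surjectivity function of Beame and Machmouchi [BM12], and the gadget in Section 5 is a relative of theirs.

Our proof of the switching lemma uses the decoding argument of Razborov [R95]. The idea of decoding from a random completion appears in Kelley's work on derandomized switching lemmas [K21].

### 1.4 Paper outline

Section 2 fixes notation. Section 3 states the switching lemma and derives its consequence for circuits, and Section 4 proves the lemma. Section 5 constructs the projections. Section 6 defines the hard functions and proves Theorems 1.1–1.3. Theorem 1.4 is proved in Appendix A.

## 2 Preliminaries

We write $[K]=\{1,\dots,K\}$, and $\log$ denotes the binary logarithm.

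Circuits have negations only at the inputs. The *size* of a circuit is its number of gates. A literal has *height* $0$, and the height of a gate is one more than the largest height of its inputs. The *depth* of a circuit is the height of its output gate. A circuit of depth less than $d$ is regarded as both $\Sigma_d$ and $\Pi_d$.

We also consider Boolean-valued functions of variables that range over $[K]$. A *$t$-junta* is such a function that depends on at most $t$ variables. A *decision tree* queries one variable at each internal node and branches $K$ ways. We write $\mathrm{DT}(f)$ for the least depth of a decision tree for $f$. Considering the accepting and the rejecting paths gives the following fact.

**Fact 2.1.** *If $\mathrm{DT}(f)\le t$, then $f$ is both an OR of $t$-juntas and an AND of $t$-juntas.*

We use the Chernoff bound in the following form.

**Fact 2.2.** *Let $Z$ be a sum of independent random variables with values in $[0,B]$, and suppose $\mathbb E Z\le\mu$. For $0<\delta\le1$,*
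$$\Pr\big[|Z-\mathbb EZ|\ge\delta\mu\big]\le2e^{-\delta^2\mu/(3B)}.$$

## 3 Main results

In this section we define the projections that we use and describe their effect on circuits.

### 3.1 Hiding projections

**Definition 3.1.** A *gadget* on a set $B$ of variables is a map $\pi\colon[K]\to[K]^B$. A variable $i\in B$ is *free* in $\pi$ if $\pi(y)_i$ is not constant as a function of $y$. A random gadget $\pi$ is *$q$-hiding* if
$$\Pr[\,i\text{ is free in }\pi\mid\pi(y)=x\,]\le q$$
for all $i$, $y$ and $x$ such that the condition has positive probability.

A *$q$-hiding projection* consists of a partition of the variables into blocks, together with independent $q$-hiding gadgets $\pi_b$, one for each block $b$. We write $f|_\pi$ for the function obtained from $f$ by substituting $\pi_b(y_b)$ for each block $b$, where the $y_b$ are new variables.

**Theorem 3.2 (Switching under hiding projections).** *Let $f$ be an OR of $t$-juntas, and let $\pi$ be a $q$-hiding projection. If $8K^2qt\le1$, then*
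$$\Pr[\mathrm{DT}(f|_\pi)>t]\le4^{-t}.$$

By negation, the same bound holds for an AND of $t$-juntas.

### 3.2 Collapsing a circuit

Let $K=2^k$, and identify $[K]$ with $\{0,1\}^k$. Suppose that the input bits of a circuit are partitioned into *leaves*, each of which is a pair $(a,a')$ of $k$-bit strings. We apply a sequence of substitutions.

- **Stage 0.** Independently for each leaf, choose one of its two strings by a fair coin and fix it to a uniform value $\rho$. Replace the other string with $\rho\oplus y$, where $y$ is a new variable. Then $a\oplus a'=y$, and a uniform $y$ gives a uniform pair $(a,a')$.
- **A $q$-hiding stage.** First fix some of the current variables to constants. Then apply a $q$-hiding projection to the remaining ones, using fresh randomness. The constants, the blocks and the distributions of the gadgets may depend on all earlier choices.

**Corollary 3.3.** *Let $t\ge1$ be an integer with $8K^2qt\le1$, and let $C$ be a $\Pi_d$ circuit of size $S$. Apply Stage 0, followed by $d-2$ stages that are $q$-hiding. Except with probability $S\cdot(3/4)^t$, the resulting function is an AND of $t$-juntas.*

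*Proof.* We maintain that after Stage $j$, every gate of height at most $j+1$ has a decision tree of depth at most $t$. A gate that has such a tree keeps it, because every old variable is a function of at most one new variable.

Consider a gate of height 1. If it reads at most $t$ leaves, then it becomes a $t$-junta in Stage 0. Otherwise, select one of its literals from each of $t$ distinct leaves. Independently, each of these literals is fixed with probability $1/4$ to the value that determines the gate. So the gate becomes constant except with probability $(3/4)^t$.

Now consider a gate of height $j+1\ge2$, and assume that no failure has occurred before Stage $j$. By Fact 2.1, the gate computes an OR or an AND of $t$-juntas. By Theorem 3.2, it fails to acquire the required tree with probability at most $4^{-t}$.

Take a union bound over the gates. If none fails, all gates of height at most $d-1$ end with trees of depth at most $t$. Fact 2.1 then gives the claim. ∎

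## 4 Proof of switching lemma for hiding projections

In this section we prove Theorem 3.2. Write $f=T_1\vee T_2\vee\cdots$, and call the $T_i$ *terms*. Fix an ordering of the at most $t$ variables of each term.

### 4.1 The canonical decision tree

For a fixed $\pi$, we compute $f|_\pi$ in rounds. In each round, let $T$ be the first term such that $T|_\pi$ is not identically zero given the answers so far. If there is no such term, output 0.

Otherwise, let $J$ be the set of unqueried blocks that contain a free variable of $T$. Given the answers so far, $T|_\pi$ depends only on the variables $y_b$ with $b\in J$. If $J$ is empty, then $T|_\pi$ is identically one, and we output 1. Otherwise, we query these variables in a fixed order and start the next round.

The *record* of a root-to-leaf path lists three items for each query:

- the position in $T$ of the first free variable that lies in the queried block;
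- the answer to the query;
- a bit indicating whether the query ends its round.

There are at most $(2tK)^s$ possible records of length $s$. We say that $\pi$ *admits* a record if some path of its tree has that record. Such a path is unique, since the record contains the answers.

**Lemma 4.1.** *For every record $\omega$ of length $s$, we have $\Pr[\pi\text{ admits }\omega]\le(Kq)^s$.*

The lemma implies the theorem, since
$$\Pr[\mathrm{DT}(f|_\pi)>t]\le\sum_{s>t}(2tK^2q)^s\le\sum_{s>t}4^{-s}\le4^{-t}.$$

### 4.2 Proof of Lemma 4.1

Suppose that $\pi$ admits $\omega$. In each round of the corresponding path, some assignment to $(y_b)_{b\in J}$ satisfies the current term, given the answers from earlier rounds. Take the first such assignment. Together, these assignments give a value $\tau_b$ to each of the $s$ queried blocks.

Let $z$ be a uniform assignment to all the variables $y_b$, independent of $\pi$. Let $\mathcal E$ be the event that $\pi$ admits $\omega$ and that $z_b=\tau_b$ for every queried block. Then
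$$\Pr[\mathcal E]=K^{-s}\Pr[\pi\text{ admits }\omega].\tag{1}$$

Consider the following procedure. It receives $\omega$, $z$, and the assignment $x$ defined by $x_b=\pi_b(z_b)$. For each round of $\omega$, it finds the first term that the current assignment satisfies. Then, for each query of that round, it does the following.

1. It takes the variable $i$ at the recorded position of this term. Let $b$ be the block of $i$.
2. It checks that $b$ has not been opened, and *opens* $b$ by looking at $\pi_b$.
3. It checks that $i$ is free in $\pi_b$.
4. It replaces the current assignment to $b$ with $\pi_b(\sigma)$, where $\sigma$ is the recorded answer.

The procedure aborts if a check fails, or if the required term or variable does not exist.

We claim that it does not abort when $\mathcal E$ occurs. By induction, at the start of a round the current assignment is the image under $\pi$ of the following values: the recorded answers on the blocks from earlier rounds, and $z$ elsewhere. All terms preceding the term $T$ of this round are identically zero under those answers. The term $T$ itself is satisfied, because $z$ agrees with $\tau$ on $J$. Hence the procedure finds $T$, opens exactly the blocks in $J$, and passes all its checks.

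On the other hand, condition on $z$ and $x$. The gadgets remain independent, and $\pi_b$ is conditioned only on $\pi_b(z_b)=x_b$. Each variable tested in Step 3 is determined by $\omega$, $z$, $x$ and the gadgets opened earlier, and it lies in a new block. Given the history, it is therefore free with probability at most $q$.

It follows that the procedure passes all $s$ tests with probability at most $q^s$. So $\Pr[\mathcal E]\le q^s$, and (1) completes the proof. ∎

## 5 Hiding projections from missing words

Let $V=[K]^c$ and $N=K^c$. We call the elements of $V$ *words*. A list $X\in V^L$ is viewed as an assignment to $cL$ variables.

Fix $U\subseteq V$. For $v\in U$, let $\Omega_v\subseteq V^L$ be the set of lists in which $v$ is the only word of $U$ that does not appear. These sets are disjoint. They also have equal size, since exchanging the words $v$ and $v'$ throughout a list is a bijection from $\Omega_v$ to $\Omega_{v'}$.

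**Lemma 5.1.** *Suppose that the sets $\Omega_v$ are nonempty. For each $y\in[K]$, let $U_y\subseteq U$ be a set of $R\geq1$ words with first letter $y$, and let $\Omega^y=\bigcup_{v\in U_y}\Omega_v$. There is a $(1/R)$-hiding random gadget $\pi\colon[K]\to V^L$ such that $\pi(y)$ is uniform on $\Omega^y$ for every $y$.*

*Proof.* Choose independent uniform words $w^y\in U_y$ for $y\in[K]$, and then choose a uniform $X\in\Omega_{w^1}$. Let $\pi(y)$ be the list obtained from $X$ by exchanging $w^1$ and $w^y$.

Given $w^1,\dots,w^K$, the list $\pi(y)$ is uniform on $\Omega_{w^y}$. Hence $\pi(y)$ is uniform on $\Omega^y$. Moreover, it is independent of the words $w^{y'}$ with $y'\ne y$.

An entry of the list can vary only if its value belongs to $\{w^1,\dots,w^K\}$. Condition on $\pi(y)=x$, and consider an entry of $x$ with first letter $y'$. If $y'=y$, then this entry differs from $w^y$, because $w^y$ does not appear in $x$. If $y'\ne y$, then it equals $w^{y'}$ with probability at most $1/R$. So each variable in this entry is free with probability at most $1/R$. ∎

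## 6 Applications

In this section we define the hard functions and prove the three hierarchy theorems.

### 6.1 The hard function

Let $K=2^k$, $c\ge2$ and $N=K^c$. Let $M_1,\dots,M_{d-1}$ be integers between $N/2$ and $N^2$.

Consider a tree with its leaves at level 0 and its root at level $d-1$. A node at level $j\ge1$ has $cM_j$ children, which are grouped into $M_j$ ordered $c$-tuples called *cells*. Each leaf holds two $k$-bit input strings. The number of input bits is therefore
$$n_K=2k\prod_{j=1}^{d-1}(cM_j).$$

An input determines a set $Y(u)\subseteq[K]$ at every node $u$, as follows.

- A leaf holding $(a,a')$ has $Y(u)=\{a\oplus a'\}$.
- A cell $(u_1,\dots,u_c)$ *covers* the words in $Y(u_1)\times\dots\times Y(u_c)$.
- For an internal node $u$, the set $Y(u)$ consists of the first letters of the words that no cell of $u$ covers.

Let $\mathbf 1$ be the word $(1,\dots,1)$. We define $F=1$ if and only if some cell of the root covers $\mathbf 1$.

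**Proposition 6.1.** *The function $F$ has a $\Sigma_d$ circuit with $n_K\cdot N^{O(c)}=n_K^{1+O(c/d)}$ wires.*

*Proof.* Write $\mathrm{Cov}(e,v)$ for the statement that the cell $e$ covers the word $v$. We show that it has a $\Sigma_{j+1}$ circuit with top fan-in at most $N^c$ whenever $e$ is a cell of a node at level $j$.

For $j=1$, it is a DNF with $N$ terms. For $j\ge2$ and $e=(u_1,\dots,u_c)$,
$$\mathrm{Cov}(e,v)=\bigvee_{\substack{w^1,\dots,w^c\in V\\ w^i\text{ has first letter }v_i}}\ \bigwedge_{i=1}^c\ \bigwedge_{\text{cells }e'\text{ of }u_i}\neg\,\mathrm{Cov}(e',w^i).$$
Each negated statement is $\Pi_j$, and its top gate merges with the displayed conjunctions. This proves the claim. The function $F$ is an OR of statements $\mathrm{Cov}(e,\mathbf 1)$ at level $d-1$, so it is $\Sigma_d$.

There are at most $n_KN$ pairs $(e,v)$, and each contributes $N^{O(c)}$ wires. Finally, $n_K\ge N^{d-1}$. ∎

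**Parameters.** We always use
$$q=\frac{2K}{N},\qquad t=\left\lfloor\frac{N}{16K^3}\right\rfloor,$$
so that $8K^2qt\le1$. For Theorems 1.1–1.3 we take $c=\lceil6/\varepsilon\rceil$.

Given $n$, we choose the largest power of two $K$ for which the construction uses at most $n$ bits, and we ignore the remaining bits. In these constructions $M_j=O(K^{c+1}\log K)$, and we use a constant number of trees. Since the construction for $2K$ does not fit, we get $n\le K^{(c+2)(d-1)}$ once $K$ exceeds a constant depending on $\varepsilon$. Consequently $n^{(1-\varepsilon)/(d-1)}\le K^{c-4}$. For large $K$, this gives
$$S\le2^{n^{(1-\varepsilon)/(d-1)}}\quad\Longrightarrow\quad S\cdot(3/4)^t\le2^{-K}.\tag{2}$$

### 6.2 The worst-case hierarchy

*Proof of Theorem 1.3.* Take $M_j=N-1$ for all $j$. A sufficiently small $\gamma$ ensures that $K$ is large enough for (2). Suppose that a $\Pi_d$ circuit of size $S<(4/3)^t$ computes $F$.

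After Stage 0, every leaf $u$ has a variable $y_u$ with $Y(u)=\{y_u\}$. Suppose that the same holds at level $j-1$, where $1\le j\le d-2$. The cells of a node $u$ at level $j$ then form a list of $N-1$ words.

In Stage $j$, apply Lemma 5.1 independently to each such list, with $U=V$ and $R=N/K$. This is a $q$-hiding stage. The only word missing from the list of $u$ has first letter $y_u$, so $Y(u)=\{y_u\}$ holds at level $j$ as well.

After Stage $d-2$, the function $F$ asks whether a list of $N-1$ unrestricted words contains $\mathbf 1$. By Corollary 3.3, for some outcome of the stages this function is an AND of $t$-juntas.

Take a list that does not contain $\mathbf 1$, and a junta that rejects it. Since $t<N-1$, this junta ignores some entry. Changing that entry to $\mathbf 1$ gives a contradiction. Thus every $\Pi_d$ circuit for $F$ has size at least $(4/3)^t$.

Finally, add one input bit $z$ and consider $F\oplus z=(F\wedge\neg z)\vee(\neg F\wedge z)$. By Proposition 6.1, this function has a circuit of depth $d+1$ with the claimed number of wires. A $\Pi_d$ circuit for it gives one for $F$ by setting $z=0$. A $\Sigma_d$ circuit for it gives a $\Pi_d$ circuit for $F$ by setting $z=1$ and negating. The theorem now follows from (2). ∎

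**Remark 6.2.** For fixed $d$, we may instead take $K=2$ and let $c=\log N$ grow. Then $t=\lfloor N/128\rfloor$. The same proof gives a function with depth-$(d+1)$ circuits of size $n^{O(\log n)}$ that requires size $2^{\Omega(n^{1/(d-1)}/\log n)}$ at depth $d$.

### 6.3 The average-case hierarchy

On a uniform input, a node may miss no word at all, or several words. We choose the lists long enough that missing one word is unlikely, and missing two is much less likely still.

From now on $d$ and $c$ are fixed and $K\to\infty$. The notation $\tilde O$ hides powers of $\log K$, and *negligible* means $K^{-\omega(1)}$. Put
$$\eta=K^{-1/c},\qquad\lambda=\ln(N/\eta),\qquad\eta_0=1,\qquad\eta_j=\eta\quad(j\ge1),$$
and take
$$M_j=\left\lceil\frac{N\lambda}{\eta_{j-1}^{\,c}}\right\rceil\quad(1\le j\le d-2),\qquad M_{d-1}=\left\lceil\frac{N\ln2}{\eta^c}\right\rceil.$$

#### 6.3.1 The projections

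After Stage $j$, every node $u$ at level $j$ will be either *live* or *dead*. The input bits below a live node are functions of one variable $y_u$, and $Y(u)=\{y_u\}$. The input bits below a dead node are constants. After Stage 0, all leaves are live.

Call a cell *open* if all its nodes are live, and *closed* otherwise. For $1\le j\le d-2$, Stage $j$ treats each node $u$ at level $j$ independently, in three steps.

1. Fix the variables in the closed cells of $u$ to independent uniform values. Let $U$ be the set of words that no closed cell covers. Let $L$ be the number of open cells, and view these cells as a list in $V^L$.
2. Let $R$ be the minimum, over $y\in[K]$, of the number of words in $U$ with first letter $y$. If $R<N/(2K)$, put $\Omega=\emptyset$. Otherwise, let $U_y$ consist of the first $R$ words in $U$ with first letter $y$, and put $\Omega=\bigcup_y\Omega^y$ in the notation of Section 5.
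3. With probability $|\Omega|/N^L$, declare $u$ live and apply the gadget of Lemma 5.1 to the list. Otherwise, declare $u$ dead and fix the list to a uniform element of $V^L\setminus\Omega$.

At a live node, exactly one word is uncovered, and its first letter is $y_u$. Hence $Y(u)=\{y_u\}$, as required. We may make all the other choices before sampling the gadgets, and $1/R\le q$ at every live node. So this is a $q$-hiding stage.

The sets $\Omega^y$ are disjoint and have equal size. Therefore a uniform $y_u$ makes the list of a live node uniform on $\Omega$. Averaging over the two cases of Step 3, the list is uniform on $V^L$. By induction on the stages, we obtain the following.

**Claim 6.3.** *After any stage, assigning independent uniform values to the remaining variables produces a uniform input. Here the probability includes the randomness of the stages.*

#### 6.3.2 The function survives

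Let $\alpha_j$ be the probability that a node $u$ at level $j$ is live. Let $p_j=\mathbb E|Y(u)|$ on a uniform input. By Claim 6.3, we have $\alpha_j\le p_j$.

The definition of $Y$ commutes with permuting the alphabet, so $\Pr[y\in Y(u)]=p_j/K$ for each $y\in[K]$. Also, $u$ is live and has value $y$ with probability $\alpha_j/K$. Distinct nodes on a level are independent. Hence, for a cell $e$ made of nodes at level $j$ and for any word $v$,
$$\Pr[e\text{ is open}]=\alpha_j^c,\qquad\Pr[e\text{ is closed and covers }v]=\frac{p_j^c-\alpha_j^c}{N}.\tag{3}$$

The next lemma shows that the closed cells cover few words.

**Lemma 6.4.** *For $0\le j\le d-2$, both $\alpha_j$ and $p_j$ equal $(1\pm\tilde O(\eta))\,\eta_j$. Moreover, a node $u$ at level $j$ has $|Y(u)|>\log N$ with negligible probability.*

*Proof.* The case $j=0$ is immediate. Let $j\ge1$, and let $u$ be a node at level $j$. By induction, both $M_j\alpha_{j-1}^c$ and $M_jp_{j-1}^c$ equal $(1\pm\tilde O(\eta))N\lambda$.

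We first estimate $L$. By (3) and Fact 2.2, we have $L=(1\pm\tilde O(\eta))N\lambda$ except with probability $2e^{-\Omega(\eta^2N)}$, which is negligible. Since $\lambda=O(\log K)$, any such $L$ satisfies
$$\theta:=\left(1-\frac1N\right)^L=(1\pm\tilde O(\eta))\,\frac\eta N.\tag{4}$$

Next we estimate $R$. Fix $y\in[K]$. For a closed cell $e$ of $u$, let $W_e$ be the number of words with first letter $y$ that it covers. For an open cell, put $W_e=0$. These variables are independent, and (3) gives
$$\sum_e\mathbb EW_e=\frac{M_j(p_{j-1}^c-\alpha_{j-1}^c)}{K}\le\frac{\delta N}{K}$$
for some $\delta$ with $\eta\le\delta\le\tilde O(\eta)$.

By induction, all the $W_e$ are at most $B=(\log N)^c$ except with negligible probability. By Fact 2.2, the sum of the variables $\min(W_e,B)$ exceeds $2\delta N/K$ with probability at most $2e^{-\delta N/(3KB)}$, which is also negligible. A union bound over $y$ shows that, except with negligible probability,
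$$R\ge(1-2\delta)\,\frac NK.\tag{5}$$

Now condition on $U$ and $L$ satisfying (4) and (5). Once the remaining variables are assigned uniformly, the open cells form a uniform list $X\in V^L$. Let $Z$ be the number of words of $V$ that are absent from $X$, so that $|Y(u)|\le Z$. Any $i$ given words are all absent with probability $(1-i/N)^L\le\theta^i$. Therefore
$$\mathbb EZ=N\theta,\qquad\Pr[Z\ge i]\le(N\theta)^i.$$

The second bound, with $i=\log N$, proves the claim about $|Y(u)|>\log N$. The first gives $p_j\le(1+\tilde O(\eta))\eta$, since the excluded events have negligible probability and $|Y(u)|\le K$ always.

Finally, for each $v\in U$ we have $\Pr[X\in\Omega_v]\ge\theta-N\theta^2$. So the conditional probability that $u$ is live is at least
$$KR\,\theta(1-N\theta)\ge(1-\tilde O(\eta))\,\eta.$$
Hence $\alpha_j\ge(1-\tilde O(\eta))\eta$. Together with $\alpha_j\le p_j$, this completes the induction. ∎

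After Stage $d-2$, we perform Step 1 at the root. This preserves the conclusion of Claim 6.3. It also turns an AND of $t$-juntas into another such function.

**Corollary 6.5.** *With probability $1-\tilde O(\eta)$, the function $F$ becomes the function that asks whether the list of open cells of the root contains $\mathbf 1$, and this function accepts a $\frac12\pm\tilde O(\eta)$ fraction of its inputs.*

*Proof.* By Lemma 6.4, both $M_{d-1}\alpha_{d-2}^c$ and $M_{d-1}p_{d-2}^c$ equal $(1\pm\tilde O(\eta))N\ln2$. By (3) and a union bound, some closed cell covers $\mathbf 1$ with probability $\tilde O(\eta)$.

By Fact 2.2, the number of open cells is $L=(1\pm\tilde O(\eta))N\ln2$ except with negligible probability. In that case $(1-1/N)^L=\frac12\pm\tilde O(\eta)$. ∎

#### 6.3.3 Proof of Theorem 1.1

It remains to compare the surviving function with an AND of juntas.

**Lemma 6.6.** *Let $X\in V^L$ be uniform, and let $A$ be the event that $X$ contains $\mathbf 1$. Suppose that $\Pr[A]\ge\frac13$. If $C$ is an AND of $t$-juntas, then*
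$$\Pr[C(X)=1\mid A]\le\Pr[C(X)=1\mid\neg A]+\frac{3t}{N}.$$

*Proof.* Let $X^0$ be a uniform list that does not contain $\mathbf 1$. Independently, choose $I\subseteq[L]$ by including each position with probability $1/N$, conditioned on $I\ne\emptyset$. Let $X^1$ be obtained from $X^0$ by writing $\mathbf 1$ in the positions of $I$. Then $X^0$ and $X^1$ are distributed as $X$ given $\neg A$ and given $A$, respectively.

If $C(X^0)=0$, fix a junta that rejects $X^0$. It reads at most $t$ positions, and each of them lies in $I$ with probability $1/(N\Pr[A])\le3/N$. If none of them does, then $C(X^1)=0$ as well. ∎

*Proof of Theorem 1.1.* The first item is Proposition 6.1. For the second, let $C$ be a $\Pi_d$ circuit of the stated size. By Claim 6.3, the agreement of $C$ with $F$ equals their expected agreement after all the substitutions.

By (2), the conclusions of Corollaries 3.3 and 6.5 both hold with probability $1-\tilde O(\eta)$. Fix such an outcome, and let $g(b)=\Pr[C=1\mid F=b]$ over the remaining variables. By Lemma 6.6, the agreement is
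$$\Pr[F=1]\,g(1)+\Pr[F=0]\,(1-g(0))\le\frac12+\frac{3t}{2N}+\tilde O(\eta).$$
Since $t/N\le K^{-3}$ and $\eta=K^{-1/c}$, the overall agreement is at most $\frac12+n^{-\Omega_{d,\varepsilon}(1)}$. ∎

### 6.4 Depth $d+1$ versus depth $d$ on average

*Proof of Theorem 1.2.* Let $r=\lceil\varepsilon^{-2}\rceil$, and let $H=F_1\oplus\dots\oplus F_r$, where the $F_i$ are copies of the function from Section 6.3 on disjoint inputs.

Write $H$ as a DNF in $F_1,\dots,F_r$. Each term is a conjunction of $r$ circuits that are $\Sigma_d$ or $\Pi_d$. Distributing this conjunction over the top gates of the $\Sigma_d$ circuits gives a $\Sigma_{d+1}$ circuit for $H$ of size $n^{O(r/\varepsilon)}$.

Let $C$ be a depth-$d$ circuit of the stated size. We bound $|\Pr[C=H]-\frac12|$, so we may negate $C$ and assume that it is $\Pi_d$. Apply the substitutions of Section 6.3 to all $r$ trees simultaneously and independently. With probability $1-o(1)$, the circuit becomes an AND of $t$-juntas and the conclusion of Corollary 6.5 holds in every tree. Fix such an outcome.

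The vector $(F_1,\dots,F_r)$ is now within statistical distance $o(1)$ of uniform. For $b\in\{0,1\}^r$, let $g(b)$ be the probability that $C=1$ given that this vector equals $b$. Apply Lemma 6.6 to one tree, with the variables of the other trees fixed, and then average. This shows that changing a coordinate of $b$ from 0 to 1 increases $g(b)$ by at most $3t/N=o(1)$.

Let $g_i$ be the average of $g$ over the vectors of weight $i$. Then $g_{i+1}\le g_i+o(1)$, so $\sum_{i<r}|g_i-g_{i+1}|\le1+o(1)$. Up to an additive $o(1)$, the quantity $|\Pr[C=H]-\frac12|$ equals
$$2^{-r}\left|\sum_{i=0}^r(-1)^i\binom ri g_i\right|=2^{-r}\left|\sum_{i=0}^{r-1}(-1)^i\binom{r-1}{i}(g_i-g_{i+1})\right|\le\frac{1+o(1)}{2\sqrt r}.$$
Here we used $\binom{r-1}{i}\le2^{r-1}/\sqrt r$. Averaging over the outcomes gives a bound of $\varepsilon/2+o(1)$, as required. ∎

## Appendix A Proof of Theorem 1.4

In this appendix, $\tilde O$ hides powers of $\log n$. The main step rewrites an OR of ANDs as a random AND of narrow DNFs. Its proof uses isolation as in Valiant and Vazirani [VV86], and the standard fact that a short hash identifies a vector among those close to a known one.

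**Lemma A.1.** *Let $f(x)=\bigvee_{i\le m}\bigwedge_{\ell\le w}x_{i\ell}$, where $mw\le n$. There is a random function $C$ with the following properties.*

1. *$C$ is an AND of $2^{\tilde O(m^{2/3})}$ DNFs of width $\tilde O(m^{2/3})$.*
2. *$C\le f$ always.*
3. *For every $y\in f^{-1}(1)$, we have $\Pr[C(y)=1]\ge1-1/(2n)$.*

*Proof.* View the inputs as matrices with $m$ rows. We make two random choices.

First, choose a list of subsets of $[w]$, called *windows*. It contains $[w]$ itself. For each $1\le h\le\lceil\log w\rceil+1$, it also contains $O(\log n)$ independent random sets that include each element with probability $2^{-h}$. Second, assign each row independently to one of $\lceil m^{1/3}\rceil$ *groups*, uniformly at random.

For an input $x$, a row $i$ and a window $W$, *mark* the first two zeros of the row that lie in $W$, or all of them if there are fewer than two. Let $\varphi_{i,W}(x)\in\{0,1,2\}$ be their number. For a group $G$, put
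$$\Phi_G(x)=\sum_{i\in G}\sum_W\varphi_{i,W}(x).$$

Define $\kappa_i(x)\in[w]$ as follows. If some window contains exactly one zero of row $i$, take that zero in the first such window. Otherwise take the first zero of the row, or 1 if the row has no zero.

Fix $y\in f^{-1}(1)$. With probability at least $1-1/(2n)$, the following hold for a suitable $\Delta=\tilde O(m^{1/3})$ that does not depend on $y$.

- (a) For each row of $y$ that has a zero, some window contains exactly one of its zeros.
- (b) Every group has $\tilde O(m^{2/3})$ rows.
- (c) Any two groups satisfy $|\Phi_G(y)-\Phi_{G'}(y)|\le\Delta$.

For (a), a window of the appropriate density succeeds with probability at least $1/8$. Items (b) and (c) follow from Fact 2.2, since for fixed windows all the $\Phi_G(y)$ have the same mean. If (b) fails, we set $C=0$.

For each group $G$, greedily color $[w]^G$ so that distinct vectors within Hamming distance $2\Delta$ receive distinct colors. A color takes $\tilde O(\Delta)$ bits. The *signature* of an input $x\in f^{-1}(0)$ consists of:

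- the first group $G^*$ that maximizes $\Phi_G(x)$;
- the marked positions of $x$ in the rows of $G^*$;
- for every group $G$, the color of $(\kappa_i(x))_{i\in G}$.

A signature takes $\tilde O(m^{2/3})$ bits. Let $X_\sigma$ be the set of inputs in $f^{-1}(0)$ with signature $\sigma$.

Let $\tau=\tilde O(m^{2/3})$ exceed the largest possible number of marks in a group. Let $D_\sigma$ be the OR of all conjunctions of at most $\tau$ literals that vanish on $X_\sigma$. We define $C=\bigwedge_\sigma D_\sigma$, where $\sigma$ ranges over the signatures that occur. The first two properties are immediate. For the third, assume (a)–(c) and fix $\sigma$. We show that $D_\sigma(y)=1$.

If $y$ has a one in a position listed in $\sigma$, then the corresponding positive literal accepts $y$ and vanishes on $X_\sigma$. So suppose that $y$ is zero in all these positions. Let $i_0$ be an all-ones row of $y$, and let $G_0$ be its group. Every $x\in X_\sigma$ satisfies
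$$\Phi_{G_0}(x)\le\Phi_{G^*}(x)\le\Phi_{G^*}(y)\le\Phi_{G_0}(y)+\Delta.\tag{6}$$

Let $T$ be the conjunction stating that all the marked positions of $y$ in the rows of $G_0$ are zero. Suppose that $x\in X_\sigma$ satisfies $T$. Then $\varphi_{i,W}(x)\ge\varphi_{i,W}(y)$ for all $i\in G_0$ and all $W$. By (6), in all but at most $\Delta$ of these rows, equality holds for every $W$.

Consider a row $i$ where equality holds. The input $x$ has a zero in every row, so the window $[w]$ shows that $y$ has a zero in row $i$ too. The windows that contain exactly one zero are the same for $x$ and $y$, and one exists by (a). Since $x$ satisfies $T$, that zero is in the same position in both inputs. Hence $\kappa_i(x)=\kappa_i(y)$.

Thus, for every $x\in X_\sigma$ that satisfies $T$, the vector $(\kappa_i(x))_{i\in G_0}$ is within distance $\Delta$ of $(\kappa_i(y))_{i\in G_0}$. All these vectors have the same color, so they are equal. In particular, all these inputs $x$ have a zero at a common position $(i_0,\ell)$. The conjunction $T\wedge x_{i_0\ell}$ then accepts $y$ and vanishes on $X_\sigma$. If no $x\in X_\sigma$ satisfies $T$, then $T$ itself suffices. ∎

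*Proof of Theorem 1.4.* Number the levels of gates $1,\dots,d$ from the root, and let $m_j$ be the fan-in at level $j$. We give one construction for each $j\le d-1$.

For $j=1$ or $j=d-1$, use distributivity to exchange levels $j$ and $j+1$. Two adjacent levels then merge. This gives a circuit of depth $d-1$ and size $2^{\tilde O(m_j)}$.

Now let $2\le j\le d-2$, and consider a gate $g$ at level $j-1$. By duality, assume that it is an AND gate. Treat the outputs of the gates at level $j+2$ as variables, and apply Lemma A.1 to each child of $g$.

The conjunction of the resulting functions is at most $g$, and it accepts each 1-input of $g$ with probability at least $\frac12$. There are at most $2^n$ such inputs, so the OR of some $n+1$ samples computes $g$ exactly. This is an OR–AND–OR of conjunctions of $\tilde O(m_j^{2/3})$ literals.

Substitute the subformulas at level $j+2$ back for the variables. They have OR gates at the top, so a negative literal merges with its conjunction. For the positive literals, distribute the conjunction over their top gates, and merge the resulting OR with the one above it. This costs a factor of $2^{\tilde O(m_j^{2/3})}$.

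We obtain a circuit for $g$ that has its original depth $d-j+2$ and the opposite top gate. If $j=2$, this is the required $\Sigma_d$ circuit. If $j>2$, we do this for every gate at level $j-1$. The new top gates merge with level $j-2$, which leaves depth $d-1$. In both cases the size is $2^{\tilde O(m_j^{2/3})}$.

The best of these constructions has size $2^{\tilde O(s)}$, where
$$s=\min\left\{m_1,\ m_2^{2/3},\dots,m_{d-2}^{2/3},\ m_{d-1}\right\}.$$
Since $n\ge m_1\cdots m_{d-1}\ge s^{2+3(d-3)/2}=s^{(3d-5)/2}$, the theorem follows. ∎
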